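\documentclass[a4paper,11pt,oneside]{amsart}
\usepackage[leqno]{amsmath}
\usepackage{amssymb,amsthm}
\usepackage[margin=1.15in]{geometry}
\usepackage{hyperref}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}

\newcommand{\R}{\mathbb{R}}
\newcommand{\Td}{\mathbb{T}^d}
\newcommand{\M}{\mathbb{M}}
\newcommand{\pt}{\partial_t}
\newcommand{\dive}{\operatorname{div}}
\newcommand{\Lie}{\operatorname{Lie}}
\newcommand{\supp}{\operatorname{supp}}
\newcommand{\nm}[1]{[\![#1]\!]}
\newcommand{\G}{\mathcal{G}}
\newcommand{\LL}{\mathcal{L}}
\newcommand{\PP}{\mathcal{P}}
\newcommand{\KK}{\mathcal{K}}
\newcommand{\dd}{\,\mathrm{d}}

\begin{document}

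\title{Control of the Free Surface Euler Equations with Vorticity}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We consider the incompressible Euler equations with gravity and surface tension in a periodic layer with a free surface, controlled by a force that acts in a vertical column. We prove that, in any dimension, every smooth state can be driven exactly to every other smooth state of the same volume, in arbitrarily short time, if the base of the column satisfies the geometric control condition. Neither the size of the data nor the vorticity is restricted. For planar flows every column is allowed, and approximate controllability holds for every column in all dimensions. The proof removes the vorticity exactly, by an iterative scheme built on linear control problems, after the Stokes drift of vibration-induced waves has carried each particle into the column.
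\end{abstract}

\maketitle

\section{Introduction}

Let $\Td=\R^d/2\pi\mathbb{Z}^d$, $\M=\Td\times\R$, and $b,g>0$. An ideal fluid fills the layer
\[
\Omega_\eta=\{(x,y)\in\M:-b<y<\eta(t,x)\}
\]
below the free surface $\Sigma_\eta=\{y=\eta(t,x)\}$. Under the action of a force $f$, its velocity $u$ and its pressure $p$ satisfy
\begin{equation}\label{eq:euler}
\begin{cases}
\pt u+u\cdot\nabla u+\nabla p=f-g\mathbf e_y,\quad \dive u=0 & \text{in }\Omega_\eta,\\
\pt\eta=u\cdot N,\quad p=-H(\eta) & \text{on }\Sigma_\eta,\\
u\cdot\mathbf e_y=0 & \text{on }\{y=-b\}.
\end{cases}
\end{equation}
Here $N=(-\nabla_x\eta,1)$ and $H(\eta)=\nabla_x\cdot\big(\nabla_x\eta/\sqrt{1+|\nabla_x\eta|^2}\big)$. The volume is conserved, and we normalize it by $\int\eta\dd x=0$. To compare fields on different layers we use the diffeomorphism $\kappa_\eta(x,r)=(x,-b+r(b+\eta(x)))$ of $\M$, which maps $\Td\times{}]0,1[$ onto $\Omega_\eta$.

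\begin{definition}
A \emph{state} is a pair $(\eta,u)$, where $\eta\in C^\infty(\Td)$ has mean zero, $\eta>-b$, and $u\in C^\infty(\overline{\Omega_\eta},\R^{d+1})$ is divergence free and tangent to the bottom. States converge when $\eta$ and $u\circ\kappa_\eta$ converge in $C^\infty$.
\end{definition}

\begin{definition}
An open set $\omega\subset\Td$ satisfies the \emph{geometric control condition} if it meets every half-line of $\Td$.
\end{definition}

\begin{theorem}\label{thm:main}
Suppose that $d\ge1$, $T>0$, $k\ge4$, and that $\omega$ satisfies the geometric control condition. Let $(\eta_0,u_0)$ and $(\eta_1,u_1)$ be any two states. Then there exists $f\in L^\infty([0,T],C^k(\M))$ such that
\begin{enumerate}
\item $\supp f(t,\cdot)\subset\omega\times\R$ for all $t$;
\item system \eqref{eq:euler} has a unique solution with $(\eta,u\circ\kappa_\eta)\in W^{1,\infty}([0,T],C^k\times C^k)$ and $(\eta,u)|_{t=0}=(\eta_0,u_0)$, and it satisfies $(\eta,u)|_{t=T}=(\eta_1,u_1)$.
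\end{enumerate}
\end{theorem}

\begin{theorem}\label{thm:approx}
Suppose that $d\ge1$ and that $\omega\subset\Td$ is any nonempty open set. Then every state can be driven into every neighborhood of every other state, in arbitrarily short time, by a smooth force supported in $\omega\times\R$.
\end{theorem}

\begin{remark}
For planar flows, that is $d=1$, Theorem~\ref{thm:main} applies to every nonempty open set $\omega$.
\end{remark}

\begin{remark}
A pressure applied to the surface cannot replace the force, since it cannot bring a rotational flow to rest. The support of the force must also reach both the bottom and the free surface. Indeed, particles on the boundary stay there, and by \eqref{eq:kelvin} below a particle that never meets the support of $\operatorname{curl}f$ cannot lose its vorticity.
\end{remark}

In a fixed domain, the exact controllability of the Euler equations is due to Coron~\cite{Coron} in dimension two and to Glass~\cite{Glass} in dimension three. With a free surface, exact controllability was first proved by Alazard, Baldi and Han-Kwan~\cite{ABH} for $d=1$, and then by Zhu~\cite{Zhu} in all dimensions, for small irrotational waves controlled by a pressure. Haus and Pasquali~\cite{HP} recently proved local results, for $d=1$, with a constant vorticity or a variable bottom. See also Wan--Yang~\cite{WY} for hydroelastic waves, and Ding--Zhao~\cite{DZ} for stabilization with constant vorticity. In all these free surface works the equations close on the surface. To our knowledge, no controllability result was available for a general vorticity, even with small data. Theorem~\ref{thm:main} is the counterpart of the theorems of Coron and Glass for a fluid with a free surface.

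Their return method flushes the fluid through the control region with a fast potential flow. The difficulty here is that accelerating such a flow requires a pressure gradient along the boundary, while on a free surface the pressure is prescribed. We produce the missing pressure by vibrations. From \cite{ABH,Zhu} we take the idea of solving a quasi-linear control problem by freezing the coefficients of a paradifferential equation and solving linear control problems, and we apply it to the vorticity. The semiclassical observability of \cite{Zhu} enters in the last step, through Theorem~\ref{thm:zhu}. This is the only place where the geometric control condition is used.

\subsection{Kelvin Class and Potential Flows}

We identify vector fields with one-forms and write $(\Lie_v\alpha)_i=v\cdot\nabla\alpha_i+\alpha\cdot\partial_iv$. The first equation in \eqref{eq:euler} reads
\begin{equation}\label{eq:lie}
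(\pt+\Lie_u)u=f+\nabla\big(\tfrac12|u|^2-p-gy\big).
\end{equation}
Let $\Phi_t$ be the flow of $u$, and let $[\,\cdot\,]$ denote the class of a one-form modulo gradients of single valued functions. Then
\begin{equation}\label{eq:kelvin}
\frac{\mathrm d}{\mathrm dt}[\Phi_t^*u]=[\Phi_t^*f].
\end{equation}
We call $[\Phi_t^*u]$ the \emph{Kelvin class}. It records the vorticity and the circulations. A state is \emph{potential} if $u$ is a gradient, that is, if its class is zero. A \emph{pressure force} is a force of the form $f=\nabla_xP(t,x)$. Such forces preserve the Kelvin class.

For $h\in C^\infty(\Td)$, let $h^\eta$ be the harmonic function in $\Omega_\eta$ with $h^\eta=h$ on $\Sigma_\eta$ and $\partial_yh^\eta=0$ on the bottom. The Dirichlet--Neumann operator is $G(\eta)h=N\cdot\nabla h^\eta|_{\Sigma_\eta}$. If $u=\nabla\psi^\eta$ and $f=\nabla_xP$, then \eqref{eq:euler} follows from
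\begin{equation}\label{eq:zak}
\pt\eta=G(\eta)\psi,\qquad
\pt\psi+g\eta-H(\eta)+\frac{|\nabla_x\psi|^2}{2}-\frac{(\nabla_x\eta\cdot\nabla_x\psi+G(\eta)\psi)^2}{2(1+|\nabla_x\eta|^2)}=P.
\end{equation}

\begin{theorem}[{Zhu \cite[Theorem 1.1]{Zhu}}]\label{thm:zhu}
Let $T>0$, let $s$ be large enough, and let $\omega$ satisfy the geometric control condition. There is $\varepsilon_0>0$ with the following property. If $\int\eta_0\dd x=0$ and $\|(\eta_0,\psi_0)\|_{H^{s+1/2}\times H^s}<\varepsilon_0$, then for some real $P\in C([0,T],H^s)$ with $\supp P(t)\subset\omega$, system \eqref{eq:zak} has a solution in $C([0,T],H^{s+1/2}\times H^s)$ going from $(\eta_0,\psi_0)$ to $(0,0)$.
\end{theorem}

\subsection{Outline of Paper}

Section~\ref{sec:strategy} describes the method. Section~\ref{sec:reform} rewrites \eqref{eq:euler} as a paradifferential equation coupled to transport equations, and Section~\ref{sec:iteration} solves this system. Section~\ref{sec:pressure} shows that a localized pressure can imitate an arbitrary one. The vorticity is removed in Section~\ref{sec:vorticity}, and the main theorems are deduced in Section~\ref{sec:end}. Appendix~\ref{app:para} states the paradifferential results we quote, and Appendix~\ref{app:linear} treats a linear equation.

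\section{Strategy of Proof and Some Notations}\label{sec:strategy}

\subsection{Reduction to Potential States}

A solution is \emph{admissible} if it is smooth, and if its force is smooth, is bounded with all its derivatives, is supported in $\omega\times\R$, and vanishes near the initial and final times. Admissible solutions can be concatenated. They can also be reversed, by $(\eta,u,f)(t)\mapsto(\eta,-u,f)(T-t)$. Both main theorems will follow from the next one.

\begin{theorem}\label{thm:potential}
Suppose that $\omega$ is a nonempty open set, $z_0$ is a state, and $z_*$ is a potential state. Then there is a sequence of admissible solutions starting from $z_0$, whose durations tend to zero, and whose final states are potential and converge to $z_*$.
\end{theorem}

The final states must be exactly potential for Theorem~\ref{thm:zhu} to apply. A small residual vorticity would not do.

\subsection{Iterative Scheme}

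Once the velocity is frozen, removing a piece $\alpha$ of the Kelvin class is a linear control problem for a transport equation. If $\alpha$ lies in the column and $\beta(t)$ goes from $0$ to $1$, it is solved by the force $-\beta'\alpha$. This force is one derivative too rough for the iteration, and a localized gradient restores the derivative.

The Cauchy problem for rotational flows is studied in \cite{Schweizer,CS,SZ}. We need estimates for forces that are bounded only in $L^1$ in time, and for large velocities, so we give a complete proof. It uses a second order equation for the surface, in the spirit of Shatah--Zeng~\cite{SZ} and Sun--Wang--Zhang~\cite{SWZ}, and the paralinearization of \cite{AM,ABZ}.

\subsection{Vibrations}

Let $a$ be supported in $\omega$. Apply the pressure impulse $\mu a$, wait for a time $\mu^{-2}$, and apply the impulse $-\mu a$. As $\mu\to\infty$, the net effect is an impulse which, outside $\omega$, equals $(G(\eta)a)^2/2(1+|\nabla_x\eta|^2)$. Since $G(\eta)$ is nonlocal, this function is essentially arbitrary.

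The use of quadratic effects of large and fast controls goes back to Agrachev--Sarychev~\cite{AS}, and the three-step cycle appears for instance in Duca--Nersesyan~\cite{DN}. The density statement is a Runge property of the kind found by Ghosh--Salo--Uhlmann~\cite{GSU}.

\subsection{Stokes Drift}

With an arbitrary pressure, the motion of the surface can be prescribed. If that motion is fast, the particles nearly follow the associated potential flow. A small progressive wave then carries any given particle into the column, by the drift discovered by Stokes~\cite{Stokes}. We cut the Kelvin class into finitely many pieces by a partition of unity and remove them one at a time, as in \cite{Coron,Glass}. For the control of particles in a fixed domain, see Glass--Horsin~\cite{GH}.

\subsection{Notations}

We write $\|\cdot\|_s$ for the $H^s$ norm on $\Td$, $\Omega_\eta$ or $\M$. The letter $\sigma$ denotes an integer, and $\sigma_0=d+10$. The relation $a=O(\varepsilon)$ means that every Sobolev norm of $a$ is at most a constant times $\varepsilon$; functions on $\Omega_\eta$ are first composed with $\kappa_\eta$. The projection on functions of mean zero is $\pi_0$.

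Fix a Seeley extension operator $E$ in the variable $r$, from $[0,1]$ to functions supported in $[-1,2]$. Set $E_\eta v=(E(v\circ\kappa_\eta))\circ\kappa_\eta^{-1}$. This extends $v$ from $\Omega_\eta$ to $\M$ without enlarging its horizontal support.

For a one-form $\alpha$ on $\M$, set
\[
\nm{\alpha}_\sigma=\|\alpha\|_{\sigma-1}+\|\mathrm d\alpha\|_{\sigma-1},\qquad q[\alpha]=-(1-\Delta)^{-1}\dive\alpha .
\]
The Fourier transform of $\alpha-\nabla q[\alpha]$ is $(\hat\alpha+|\xi|^2\hat\alpha-\xi(\xi\cdot\hat\alpha))/(1+|\xi|^2)$. Hence
\begin{equation}\label{eq:gain}
\|\alpha-\nabla q[\alpha]\|_\sigma+\|q[\alpha]\|_\sigma\le C\nm{\alpha}_\sigma .
\end{equation}

\section{Reformulation of Problem}\label{sec:reform}

A \emph{configuration} is a quadruple $c=(\eta,\theta,w,\alpha)$, where $\eta>-b$ and $\theta$ are smooth functions of mean zero on $\Td$, and $w,\alpha\in H^\infty(\M)$ are one-forms. For a parameter $\mu\ge1$, set
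\[
|c|_\sigma=\|\eta\|_{\sigma+1}+\mu^{-1}\big(\|\theta\|_{\sigma-1/2}+\nm{w}_\sigma\big)+\nm{\alpha}_\sigma .
\]
We take $\mu=1$ unless otherwise stated. We say that $c$ is \emph{$(\sigma,M)$-bounded} if $|c|_\sigma\le M$ and $b+\eta\ge1/M$.

In this section $\sigma\ge\sigma_0$, and $c$ is $(\sigma-1,M)$-bounded. The constants in $\lesssim$ depend on $\sigma$, on $M$ and on the cutoff $\zeta$ introduced below, but not on $\mu$. Since $\|\eta\|_\sigma\le M$, composition with $\kappa_\eta^{\pm1}$, the extension $E_\eta$ and the trace on $\Sigma_\eta$ obey their usual bounds on $H^j$ for $j\le\sigma$.

\subsection{Reconstruction of Velocity}

\begin{lemma}\label{lem:elliptic}
Suppose that $\Delta\varphi=h_0$ in $\Omega_\eta$, that $\partial_y\varphi=h_1$ on the bottom, and that either $\varphi=h_2$ or $N\cdot\nabla\varphi=h_2$ on $\Sigma_\eta$. Set $D_j=\|h_0\|_{j-1}+\|h_1\|_{j-1/2}+\|h_2\|_{j\pm1/2}$, with the sign $+$ in the first case. Then
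\[
\|\nabla\varphi\|_{\sigma-1}\lesssim D_{\sigma-1},\qquad
\|\nabla\varphi\|_\sigma\lesssim D_\sigma+\|\eta\|_{\sigma+1}D_{\sigma-1}.
\]
\end{lemma}

\begin{proof}
The function $\varphi\circ\kappa_\eta$ solves a uniformly elliptic equation in divergence form on a fixed strip. Its coefficients are smooth functions of $(r,\eta,\nabla_x\eta)$, so their $H^{\sigma-1}$ norms are $\lesssim1$ and their $H^\sigma$ norms are $\lesssim1+\|\eta\|_{\sigma+1}$. Differentiate in $x$, apply the variational estimate, and recover the derivatives in $r$ from the equation. Moser's product and commutator inequalities give the two bounds.
\end{proof}

The same estimates apply to differences and to derivatives with respect to a parameter. Thus $\nabla\varphi\circ\kappa_\eta$ depends smoothly on $\eta$ and the data in $C^\infty$, and it is Lipschitz on bounded sets with the loss of two derivatives.

Let $u=U(\eta,\theta,w)$ be the unique field in $\Omega_\eta$ that is divergence free and tangent to the bottom, and satisfies $u\cdot N=\theta$ on $\Sigma_\eta$ and $[u]=[w]$. It is obtained by adding to $w-\nabla q[w]$ the gradient of the solution of a Neumann problem, which is solvable because $\int\theta\dd x=0$. Let $\tilde u=E_\eta u$, and let $V$ be the horizontal part of $u|_{\Sigma_\eta}$. By \eqref{eq:gain} and Lemma~\ref{lem:elliptic},
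\begin{equation}\label{eq:u}
\|\tilde u\|_{\sigma-1}+\|V\|_{\sigma-3/2}\lesssim\mu,\qquad
\|\tilde u\|_\sigma+\|V\|_{\sigma-1/2}\lesssim\mu(1+|c|_\sigma).
\end{equation}

\subsection{Form of the Control}

Fix a smooth field $f_0(t,x,y)$ that is bounded with all its derivatives, a smooth function $\beta(t)$, and $\zeta\in C^\infty(\Td)$. We use the force
\begin{equation}\label{eq:force}
f=f_0-\beta'\big(\zeta\alpha-\nabla(\zeta q[\alpha])\big),
\qquad\text{and we set}\qquad F=E_\eta f_0-\beta'\zeta\alpha .
\end{equation}
Then $[f]=[F]$ in $\Omega_\eta$. Put $m_\sigma(t)=\|f_0(t)\|_{C^\sigma}+|\beta'(t)|$. The bracket in \eqref{eq:force} equals $\zeta(\alpha-\nabla q[\alpha])-q[\alpha]\nabla\zeta$. So \eqref{eq:gain} gives, with the norms of $f$ taken on $\Omega_\eta$,
\begin{equation}\label{eq:f}
\|f\|_{\sigma-1}+\nm{F}_{\sigma-1}\lesssim m_\sigma,\qquad
\|f\|_\sigma+\nm{F}_\sigma\lesssim m_\sigma(1+|c|_\sigma).
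\end{equation}

\subsection{Equation for the Surface}

Define $p=-H(\eta)^\eta+p_u+p_f$, where $p_u=p_f=0$ on $\Sigma_\eta$ and
\[
\Delta p_u=-\operatorname{tr}\big((\nabla u)^2\big),\quad \partial_yp_u|_{y=-b}=-g,\qquad
\Delta p_f=\dive f,\quad\partial_yp_f|_{y=-b}=f\cdot\mathbf e_y .
\]
Our reformulation of \eqref{eq:euler} is the system
\begin{equation}\label{eq:reduced}
\begin{cases}
\pt\eta=\theta,\\
\pt\theta=\pi_0\big(N\cdot(f-\nabla p)-2V\cdot\nabla_x\theta-V\otimes V:\nabla_x^2\eta\big),\\
(\pt+\Lie_{\tilde u})w=F,\qquad(\pt+\Lie_{\tilde u})\alpha=0 .
\end{cases}
\end{equation}

\begin{proposition}\label{prop:equiv}
If $c$ is a smooth solution of \eqref{eq:reduced}, then $(\eta,u,p)$ solves \eqref{eq:euler} with the force \eqref{eq:force}.
\end{proposition}

\begin{proof}
In $\Omega_\eta$ we have $[u]=[w]$ and $[F]=[f]$, and $\pt+\Lie_u$ maps gradients to gradients. Hence \eqref{eq:lie} holds with some function $\hat p$ in place of $p$. Taking the divergence, and the vertical component on the bottom, we see that $p-\hat p$ is harmonic with zero normal derivative on the bottom.

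Next write $\pt\eta=u\cdot N$ as $(\pt+V\cdot\nabla_x)\eta=u\cdot\mathbf e_y|_{\Sigma_\eta}$, and apply $\pt+V\cdot\nabla_x$ once more. This gives
\[
\pt\theta+2V\cdot\nabla_x\theta+V\otimes V:\nabla_x^2\eta=N\cdot(\pt u+u\cdot\nabla u)=N\cdot(f-\nabla\hat p)-g .
\]
Comparing with \eqref{eq:reduced}, we find that $N\cdot\nabla(p-\hat p)$ does not depend on $x$. Its integral vanishes by the divergence theorem, so it is zero. Therefore $\nabla p=\nabla\hat p$. Finally $p=-H(\eta)$ on $\Sigma_\eta$ by definition.
\end{proof}

Every state $(\eta_0,u_0)$ comes from a configuration, namely $(\eta_0,u_0\cdot N,E_{\eta_0}u_0,\alpha_0)$ with any $\alpha_0$. When the force $f=f_0$ is prescribed, we take $\alpha_0=0$.

\subsection{Paralinearization}

Let $\G$ and $\LL$ be the symmetric operators of orders $1$ and $2$ that are attached to $\eta$ in Appendix~\ref{app:para}. Set
\begin{equation}\label{eq:P}
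\PP=\pt^2+2T_V\cdot\nabla_x\pt+T_{V\otimes V}:\nabla_x^2+\G\LL .
\end{equation}

\begin{proposition}\label{prop:para}
The first two equations of \eqref{eq:reduced} can be written as $\theta=\pt\eta$ and $\PP\eta=\pi_0S(t,c)$, where
\[
\|S(t,c)\|_{\sigma-1/2}\lesssim(\mu^2+m_\sigma(t))(1+|c|_\sigma).
\]
\end{proposition}

\begin{proof}
We take
\begin{align*}
S={}&\big(G(\eta)H(\eta)+\G\LL\eta\big)-N\cdot\nabla p_u+N\cdot(f-\nabla p_f)\\
&-2(V-T_V)\cdot\nabla_x\theta-(V\otimes V-T_{V\otimes V}):\nabla_x^2\eta .
\end{align*}
The first term is bounded by \eqref{eq:GH}. By \eqref{eq:u}, the function $\operatorname{tr}((\nabla u)^2)$ is $\lesssim\mu^2$ in $H^{\sigma-2}$ and $\lesssim\mu^2(1+|c|_\sigma)$ in $H^{\sigma-1}$. Lemma~\ref{lem:elliptic}, the trace theorem and Moser's inequality then bound the second term. With \eqref{eq:f} they also bound the third. For the last two terms, combine \eqref{eq:paraproduct} and \eqref{eq:u} with $\|\nabla_x\theta\|_{L^\infty}\lesssim\mu$ and $\|\nabla_x^2\eta\|_{L^\infty}\lesssim1$.
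\end{proof}

\section{Iterative Scheme}\label{sec:iteration}

\subsection{Linear Problem}

Fix an initial configuration $c_0=(\eta_0,\theta_0,w_0,\alpha_0)$. Let $\underline c$ be a path of configurations on $[0,T]$, Lipschitz in time for every norm $|\cdot|_\sigma$, with $\underline c(0)=c_0$ and $\pt\underline\eta=\underline\theta$. We underline the objects computed from $\underline c$. Define $c=\Theta(\underline c)$ by $c(0)=c_0$, $\theta=\pt\eta$, and
\begin{equation}\label{eq:linear}
\underline\PP\eta=\pi_0S(t,\underline c),\qquad
(\pt+\Lie_{\underline{\tilde u}})w=\underline F,\qquad
(\pt+\Lie_{\underline{\tilde u}})\alpha=0 .
\end{equation}
The first equation is solved in Proposition~\ref{prop:linear}, and the others by characteristics. The fixed points of $\Theta$ are the solutions of \eqref{eq:reduced}.

\begin{lemma}\label{lem:step}
Suppose that $\sigma\ge\sigma_0$, that $\underline c(t)$ is $(\sigma-1,M)$-bounded for all $t$, and that
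\[
|c_0|_{\sigma+3}\le M,\qquad\int_0^T\big(\mu^2+m_\sigma+\|\pt\underline V\|_{L^\infty}\big)\dd t\le M .
\]
Then, with $C$ depending only on $\sigma$, $M$ and $\zeta$,
\[
|c(t)|_\sigma\le C\Big(1+\int_0^t(\mu^2+m_\sigma)\,|\underline c|_\sigma\dd t'\Big).
\]
\end{lemma}

\begin{proof}
Write $\eta=\eta_0+t\theta_0+X$. Since $T\mu^2\le M$, the function $\eta_0+t\theta_0$ is bounded in $H^{\sigma+5/2}$. Hence $\|\underline\PP(\eta_0+t\theta_0)\|_{\sigma-1/2}\le C\mu^2$. The function $X$ has zero Cauchy data, and Propositions~\ref{prop:para} and~\ref{prop:linear} give the bound for $\eta$ and $\theta$.

Exterior differentiation commutes with $\Lie_v$. So if $(\pt+\Lie_v)w=F$, the usual energy estimate in $H^{j-1}(\M)$ applies to both $w$ and $\mathrm dw$. For $j\ge\sigma_0-1$ it gives
\begin{equation}\label{eq:transport}
\frac{\mathrm d}{\mathrm dt}\nm{w}_j\le C\big(\|v\|_{j-1}\nm{w}_j+\|v\|_j\nm{w}_{j-1}\big)+\nm{F}_j .
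\end{equation}
Take $j=\sigma-1$ and use \eqref{eq:u}, \eqref{eq:f} and Gronwall's lemma. We get $\nm{w}_{\sigma-1}\le C\mu$, and likewise $\nm{\alpha}_{\sigma-1}\le C$. The case $j=\sigma$ then gives the bound for $w$ and $\alpha$.
\end{proof}

\subsection{Existence and A Priori Estimates}

\begin{proposition}\label{prop:exist}
If $c_0$ is $(\sigma_0+3,M)$-bounded and $m_{\sigma_0}\le M$, then \eqref{eq:reduced} has a smooth solution starting from $c_0$, on an interval $[0,T]$ with $T>0$ depending only on $M$ and $\zeta$.
\end{proposition}

\begin{proof}
Let $\KK$ be the convex set of paths $\underline c$ as above which satisfy, for every $\sigma\ge\sigma_0$,
\[
|\underline c(t)|_\sigma\le A_\sigma e^{B_\sigma t},\qquad
|\underline c(t)-\underline c(t')|_{\sigma-2}\le D_\sigma|t-t'| .
\]
We choose the constants so that $\Theta(\KK)\subset\KK$. They will be large enough for $\KK$ to contain the path $(\eta_0+t\theta_0,\theta_0,w_0,\alpha_0)$.

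Start with $\sigma=\sigma_0$ and $B_{\sigma_0}=0$. Suppose that $T\le1$ is small in terms of $M$, $A_{\sigma_0}$ and $D_{\sigma_0}$. By interpolation, every $\underline c\in\KK$ is then $(\sigma_0-1,2M)$-bounded. By the Lipschitz dependence noted after Lemma~\ref{lem:elliptic}, we also have $\int_0^T\|\pt\underline V\|_{L^\infty}\dd t\le1$. Lemma~\ref{lem:step} gives $|c|_{\sigma_0}\le C(1+TA_{\sigma_0})$, with $C$ depending only on $M$ and $\zeta$. Take $A_{\sigma_0}\ge2C$. The equations \eqref{eq:linear} bound $|\pt c|_{\sigma_0-2}$ in terms of $M$ and $A_{\sigma_0}$, which fixes $D_{\sigma_0}$. Finally choose $T$ small as above, with $TA_{\sigma_0}\le1$.

Now let $\sigma>\sigma_0$, and suppose that the constants of index $\sigma-1$ are chosen. Lemma~\ref{lem:step} gives $|c(t)|_\sigma\le C_\sigma(1+\int_0^t|\underline c|_\sigma)$, with $C_\sigma$ independent of $A_\sigma$, $B_\sigma$ and $D_\sigma$. Take $A_\sigma,B_\sigma\ge2C_\sigma$, and then read $D_\sigma$ from the equations. The time $T$ is not changed.

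By Ascoli's theorem, $\KK$ is compact for the topology of locally uniform convergence of all spatial derivatives. Suppose that $\underline c_n\to\underline c$ in $\KK$. Then the coefficients and sources in \eqref{eq:linear} converge, so every limit point of $\Theta(\underline c_n)$ solves the linear problem attached to $\underline c$. That solution is unique, hence $\Theta$ is continuous. The Schauder--Tychonoff theorem provides a fixed point. It is smooth in time, by repeated differentiation of \eqref{eq:reduced}.
\end{proof}

\begin{proposition}\label{prop:apriori}
Let $\mu\ge1$, and let $c$ be a smooth solution of \eqref{eq:reduced} on $[0,T]$. Suppose that $c(t)$ is $(\sigma_0-1,M)$-bounded for all $t$, and that for all $\sigma\ge\sigma_0$,
\[
|c_0|_\sigma+\mu^2T+\int_0^Tm_\sigma\dd t\le M_\sigma .
\]
Then $\sup_t|c(t)|_\sigma\le C_\sigma$ for all $\sigma$, with $C_\sigma$ depending only on $M$, the sequence $(M_j)$ and $\zeta$. With constants of the same kind,
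\begin{equation}\label{eq:rates}
\pt\eta=O(\mu),\quad\pt\alpha=O(\mu),\quad
\pt\theta=N\cdot(f-\nabla p_f)+O(\mu^2),\quad\pt w=F+O(\mu^2).
\end{equation}
\end{proposition}

\begin{proof}
By \eqref{eq:euler}, $(\pt+V\cdot\nabla_x)V$ is the horizontal part of $f-\nabla p$ on $\Sigma_\eta$. Hence $\|\pt V\|_{L^\infty}\le C(\mu^2+m_{\sigma_0})$. Apply Lemma~\ref{lem:step} with $\underline c=c$, and then Gronwall's lemma, successively for $\sigma=\sigma_0,\sigma_0+1,\dots$ The relations \eqref{eq:rates} are read from \eqref{eq:reduced}; note that $N\cdot(f-\nabla p_f)$ has mean zero.
\end{proof}

In particular, for fixed data and fixed $(f_0,\beta,\zeta)$ on a bounded time interval, a solution which is $(\sigma_0-1,M)$-bounded on $[0,t]$ can be prolonged by a time that does not depend on $t$. We refer to this as the \emph{continuation principle}.

\subsection{Stability}

\begin{lemma}\label{lem:compare}
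Let $(\eta,u)$ and $(\eta',u')$ solve \eqref{eq:euler} on $[0,T]$, in the class of Theorem~\ref{thm:main}, with forces $f$ and $f+\nabla_x\pt Q$, where $Q=Q(t,x)$. Set $\rho=\eta'-\eta$, $v=u'-E_\eta u$, and $\mathcal E=\|v\|_{L^2(\Omega_{\eta'})}^2+\|\rho\|_1^2$. Then
\[
\sup_t\mathcal E(t)\le C\big(\mathcal E(0)+\sup_t\|Q(t)\|_0\big).
\]
The constant depends on the first solution and its force, on $T$, and on bounds for the following quantities: $1/(b+\eta')$; $\eta'$, $\pt\eta'$ and $u'$ in $L^\infty_tC^2$; and $\pt^2\eta'$, $p'$ and $\pt Q$ in $L^1_tL^\infty$.
\end{lemma}

\begin{proof}
Let $\varpi=p'-\pt Q-E_\eta p$. The extended fields $E_\eta u$ and $E_\eta p$ satisfy the Euler equations up to errors that are Lipschitz in space and vanish in $\Omega_\eta$. Hence, in $\Omega_{\eta'}$,
\[
(\pt+u'\cdot\nabla)v+v\cdot\nabla E_\eta u+\nabla\varpi=R,\qquad|R|+|\dive v|\le C(y-\eta)_+ .
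\]
Let $\gamma=v\cdot N'$ on $\Sigma_{\eta'}$. Reynolds' formula gives
\[
\Big|\frac12\frac{\mathrm d}{\mathrm dt}\|v\|_{L^2}^2+\int_{\Td}\varpi|_{\Sigma_{\eta'}}\,\gamma\dd x\Big|\le C(1+\|\varpi\|_{L^\infty})\,\mathcal E .
\]
The normal trace inequality gives $\|\gamma\|_{-1/2}\le C(\|v\|_{L^2}+\|\dive v\|_{L^2})\le C\mathcal E^{1/2}$. Subtracting the boundary conditions and using Taylor's formula, we find
\[
\gamma=\pt\rho+a_1\cdot\nabla_x\rho+a_2\rho,\qquad
-\varpi|_{\Sigma_{\eta'}}=\nabla_x\cdot(A\nabla_x\rho)+a_3\rho+\pt Q .
\]
Here the $a_i$ are Lipschitz in $x$, and $A$ is symmetric, positive definite, and Lipschitz in $(t,x)$. After integration by parts,
\[
\Big|\int\nabla_x\cdot(A\nabla_x\rho)\,\gamma+\frac12\frac{\mathrm d}{\mathrm dt}\int A\nabla_x\rho\cdot\nabla_x\rho\Big|
+\Big|\int a_3\rho\gamma\Big|+\Big|\frac{\mathrm d}{\mathrm dt}\|\rho\|_0^2\Big|\le C\mathcal E .
\]
Finally, $\gamma$ is bounded in $W^{1,1}_tL^2$. An integration by parts in time therefore gives $|\int_0^t\int\gamma\,\pt Q|\le C\sup_t\|Q\|_0$. We conclude by Gronwall's lemma.
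\end{proof}

Taking $Q=0$ shows that the solution with a given force and a given initial state is unique.

\begin{proposition}\label{prop:stable}
Let $z=(\eta,u)$ be a smooth solution on $[0,T]$ with a force $f$ that is bounded with all its derivatives. Let $z_n^0\to z(0)$ be states. Let $Q_n(t,x)$ be smooth functions that tend to zero uniformly, with $\pt Q_n$ bounded in $L^1_tC^j$ for every $j$. Then, for large $n$, the solution $z_n$ with initial state $z_n^0$ and force $f+\nabla_x\pt Q_n$ exists on $[0,T]$. Moreover $z_n(t)\to z(t)$ uniformly in $t$, and the flows converge uniformly.
\end{proposition}

\begin{proof}
Consider a time interval on which $b+\eta_n\ge\frac12\min(b+\eta)$ and
\[
\|\eta_n-\eta\|_{\sigma_0+1}+\|u_n\circ\kappa_{\eta_n}-u\circ\kappa_\eta\|_{\sigma_0}\le1 .
\]
There $\nm{w_n}_{\sigma_0-1}$ is bounded, by \eqref{eq:transport}. So the configurations are $(\sigma_0-1,M)$-bounded, with $M$ independent of $n$. By Proposition~\ref{prop:apriori} they are bounded in every norm, and the constant of Lemma~\ref{lem:compare} is uniform. That lemma and interpolation show that $z_n-z\to0$ in every norm, uniformly on the interval. For large $n$ the two conditions above therefore hold strictly, and the continuation principle applies. The flows converge because the fields $E_{\eta_n}u_n$ converge in $C^1$.
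\end{proof}

\section{Pulses and Vibrations}\label{sec:pressure}

Fix a reference layer $\Omega_0$. A \emph{marked state} is a triple $z=(\eta,u,\Phi)$, where $(\eta,u)$ is a state and $\Phi:\overline{\Omega_0}\to\overline{\Omega_\eta}$ is a diffeomorphism. Along a solution, $\Phi$ is composed with the flow. Marked states converge when the states converge and the maps $\Phi$ converge uniformly. The \emph{kick} by $h\in C^\infty(\Td)$ is the map
\[
K_h(\eta,u,\Phi)=(\eta,u+\nabla h^\eta,\Phi).
\]
We have $K_hK_{h'}=K_{h+h'}$, and constants act trivially.

\subsection{Short Pulses}

Let $\beta_1$ be a smooth nondecreasing function, equal to $0$ near $0$ and to $1$ near $1$.

\begin{lemma}\label{lem:pulse}
Fix $h,\zeta\in C^\infty(\Td)$. Let $c_0$ vary in a set that is bounded for every $|\cdot|_\sigma$, and on which $b+\eta_0$ is bounded below by a positive constant. Take $\beta(t)=\beta_1(t/\delta)$ and $f_0=\beta'\nabla_xh$. For small $\delta$, system \eqref{eq:reduced} has a solution on $[0,\delta]$, and
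\[
\tilde u=O(1),\qquad\eta=\eta_0+O(\delta),\qquad\alpha=\alpha_0+O(\delta).
\]
If $\alpha_0=0$, then $u(\delta)=u(0)+\nabla h^{\eta_0}+O(\delta)$.
\end{lemma}

\begin{proof}
The integrals $\int_0^\delta m_\sigma\dd t$ do not depend on $\delta$. Suppose that the solution is $(\sigma_0-1,M)$-bounded on $[0,t]$. By \eqref{eq:rates}, $\eta-\eta_0$ and $\alpha-\alpha_0$ are $O(\delta)$, with constants depending on $M$.

The terms $N\cdot(f-\nabla p_f)$ and $F$ in \eqref{eq:rates} are $\beta'(t)$ times quantities that depend only on $\eta$ and $\alpha$. So if $\delta$ is small in terms of $M$, their norms in $H^{\sigma_0}$ are at most $C_0\beta'$, with $C_0$ independent of $M$. It follows that
\[
|c(t)|_{\sigma_0-1}\le|c_0|_{\sigma_0-1}+C_0'+C(M)\delta ,
\]
with $C_0'$ independent of $M$. Choose $M$ large and then $\delta$ small. The continuation principle gives a solution on $[0,\delta]$ with the stated bounds.

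If $\alpha_0=0$, then $\alpha=0$ and $f-\nabla p_f=\beta'\nabla h^\eta$. Integrating \eqref{eq:rates}, we get
\[
\theta(\delta)=\theta_0+G(\eta_0)h+O(\delta),\qquad w(\delta)=w_0+E_{\eta_0}\nabla_xh+O(\delta).
\]
The last assertion follows from the definition of $U$.
\end{proof}

\begin{definition}
We write $z\rightsquigarrow z'$ \emph{in time $\tau$} if the following holds. For every sequence $z_n\to z$ of marked states there are, for large $n$, admissible solutions starting from $z_n$, with pressure forces, whose durations tend to $\tau$ and whose final marked states tend to $z'$.
\end{definition}

This relation is transitive, and the times add. By a diagonal argument, it is preserved under limits in $(z',\tau)$. Proposition~\ref{prop:stable} shows that $z(0)\rightsquigarrow z(\tau)$ in time $\tau$ along any smooth unforced solution. Lemma~\ref{lem:pulse} shows that
\begin{equation}\label{eq:localkick}
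z\rightsquigarrow K_hz\ \text{ in time }0,\qquad\text{for all }h\in C_c^\infty(\omega).
\end{equation}

\subsection{Quadratic Effect}

For $a\in C_c^\infty(\omega)$, let $V_a$ be the horizontal part of $\nabla a^\eta|_{\Sigma_\eta}$, and set
\[
B_\eta(a)=\tfrac12\big|\nabla a^\eta|_{\Sigma_\eta}\big|^2-V_a\cdot\nabla_xa .
\]
Outside the support of $a$, the gradient of $a^\eta$ is normal to the surface. Hence
\begin{equation}\label{eq:B}
B_\eta(a)=\frac{(G(\eta)a)^2}{2(1+|\nabla_x\eta|^2)}\qquad\text{on }\Td\setminus\supp a .
\end{equation}

\begin{lemma}\label{lem:vibration}
For every marked state $z=(\eta_0,u_0,\Phi)$ and every $a\in C_c^\infty(\omega)$, we have $z\rightsquigarrow K_{B_{\eta_0}(a)}z$ in time $0$.
\end{lemma}

\begin{proof}
Let $\mu$ be large. Consider the unforced solution that starts from $K_{\mu a}z$, with the initial configuration
\[
c_0=\big(\eta_0,\ u_0\cdot N+\mu G(\eta_0)a,\ E_{\eta_0}u_0,\ 0\big).
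\]
With this $\mu$ in the definition of the norms, each $|c_0|_\sigma$ is bounded uniformly in $\mu$. As long as $t\le\mu^{-2}$ and $c$ is $(\sigma_0-1,M)$-bounded, \eqref{eq:rates} gives $|c(t)-c_0|_\sigma\le C_\sigma/\mu$ for all $\sigma$. By the continuation principle, the solution exists on $[0,\mu^{-2}]$ for large $\mu$. On this interval,
\[
\eta=\eta_0+O(\mu^{-1}),\qquad u=\mu\nabla a^{\eta_0}+O(1),\qquad w=E_{\eta_0}u_0+O(\mu^{-1}).
\]
The last relation holds because $w$ is transported by a field which is $O(\mu)$. For the same reason, the particles move by $O(\mu^{-1})$.

By \eqref{eq:lie}, $u=w+\nabla\varphi$ in $\Omega_\eta$, where
\[
(\pt+u\cdot\nabla)\varphi=\tfrac12|u|^2-p-gy,\qquad\varphi(0)=\mu a^{\eta_0}.
\]
The function $\chi=\varphi|_{\Sigma_\eta}-\mu a$ vanishes at $t=0$ and satisfies
\[
(\pt+V\cdot\nabla_x)\chi=\tfrac12|u|^2-\mu V\cdot\nabla_xa+H(\eta)-g\eta=\mu^2B_{\eta_0}(a)+O(\mu).
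\]
Therefore $\chi(\mu^{-2})=B_{\eta_0}(a)+O(\mu^{-1})$.

At time $\mu^{-2}$ apply $K_{-\mu a}$, and call the result $z_\mu$. Its velocity is $w+\nabla\varphi'$, where
\[
\Delta\varphi'=-\dive w,\qquad\partial_y\varphi'|_{y=-b}=-w\cdot\mathbf e_y,\qquad\varphi'|_{\Sigma_\eta}=\chi .
\]
The first two right-hand sides are $O(\mu^{-1})$, because $(\eta_0,u_0)$ is a state. Hence $z_\mu\to K_{B_{\eta_0}(a)}z$. By \eqref{eq:localkick} and transitivity, $z\rightsquigarrow z_\mu$ in time $\mu^{-2}$. Let $\mu\to\infty$.
\end{proof}

\subsection{Unique Continuation and Arbitrary Pressures}

\begin{lemma}\label{lem:kick}
For every marked state $z$ and every $h\in C^\infty(\Td)$, we have $z\rightsquigarrow K_hz$ in time $0$.
\end{lemma}

\begin{proof}
Let $\eta$ be the surface of $z$, and let $\omega_1\Subset\omega$ be open and nonempty. We claim that the functions $G(\eta)a+a'$, with $a,a'\in C_c^\infty(\omega_1)$, are dense in $C^\infty(\Td)$.

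Let $\nu$ be a distribution that annihilates all of them. As $G(\eta)$ is a symmetric pseudodifferential operator, both $\nu$ and $G(\eta)\nu$ vanish on $\omega_1$. By local elliptic regularity, $\nu^\eta$ is smooth up to the part of $\Sigma_\eta$ above $\omega_1$, and its Cauchy data vanish there. Its extension by zero across this part is harmonic. By analyticity $\nu^\eta=0$, so $\nu=0$. The claim follows from the Hahn--Banach theorem.

Adding a constant, we may assume that $h>0$. Choose $a_n,a_n'\in C_c^\infty(\omega_1)$ such that
\[
G(\eta)a_n+a_n'\to\sqrt{2h(1+|\nabla_x\eta|^2)}\qquad\text{in }C^\infty .
\]
Let $\chi\in C_c^\infty(\omega)$ equal $1$ on $\omega_1$. By \eqref{eq:B}, $(1-\chi)B_\eta(a_n)\to(1-\chi)h$. Hence
\[
h_n=B_\eta(a_n)+\chi\,(h-B_\eta(a_n))\to h .
\]
By Lemma~\ref{lem:vibration} and \eqref{eq:localkick}, $z\rightsquigarrow K_{h_n}z$ in time $0$. Let $n\to\infty$.
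\end{proof}

\begin{proposition}\label{prop:pressure}
Let $z(t)$, $0\le t\le\tau$, be a smooth solution with a pressure force $\nabla_xP$, where $P$ is smooth and has arbitrary support. Then $z(0)\rightsquigarrow z(\tau)$ in time $\tau$.
\end{proposition}

\begin{proof}
Let $t_i=i\tau/n$ and $h_i=\int_{t_i}^{t_{i+1}}P\dd t$. Extend $\beta_1'$ by zero outside $[0,1]$. For $0<\delta<\tau/n$, set
\[
P_{n,\delta}(t,x)=\sum_{i=0}^{n-1}\delta^{-1}\beta_1'\Big(\frac{t-t_i}{\delta}\Big)h_i(x).
\]
These functions are bounded in $L^1_tC^j$ for every $j$, and $\int_0^t(P_{n,\delta}-P)=O(1/n)$ uniformly in $\delta$. Proposition~\ref{prop:stable} applies to every choice $\delta=\delta_n$. So, for large $n$, the solutions $z_{n,\delta}$ with force $\nabla_xP_{n,\delta}$ and initial value $z(0)$ exist on $[0,\tau]$. They converge to $z$ as $n\to\infty$, uniformly in $\delta$. By Proposition~\ref{prop:apriori}, they are bounded in every norm.

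Fix $n$, and let $\delta\to0$ along a subsequence. By Ascoli's theorem, $z_{n,\delta}$ converges on each $]t_i,t_{i+1}]$ to a smooth unforced solution. By Lemma~\ref{lem:pulse}, this solution starts from the image under $K_{h_i}$ of the preceding final value. Thus $z_n'=\lim_\delta z_{n,\delta}(\tau)$ is obtained from $z(0)$ by $n$ kicks and $n$ unforced evolutions. By Lemma~\ref{lem:kick} and transitivity, $z(0)\rightsquigarrow z_n'$ in time $\tau$. Finally $z_n'\to z(\tau)$.
\end{proof}

\section{Removal of Vorticity}\label{sec:vorticity}

\subsection{Prescribed Motion of the Surface}

A \emph{path} is a smooth family $\hat\eta(s)$, $0\le s\le1$, of functions of mean zero with $\hat\eta>-b$, which is constant near $s=0$ and near $s=1$. Its \emph{displacement} $\Psi$ is the time-one flow of the field $E_{\hat\eta}U(\hat\eta,\partial_s\hat\eta,0)$. It maps $\overline{\Omega_{\hat\eta(0)}}$ onto $\overline{\Omega_{\hat\eta(1)}}$ and depends continuously on the path. It is unchanged by reparametrization, so piecewise smooth families also define paths. The reversed path has displacement $\Psi^{-1}$.

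\begin{lemma}\label{lem:prescribed}
Let $(\eta_0,u_0)$ be a state, and let $\hat\eta$ be a path with $\hat\eta(0)=\eta_0$. For small $\delta>0$ there is a smooth solution on $[0,\delta]$, with a pressure force, which starts from $(\eta_0,u_0)$ and ends with $\eta=\hat\eta(1)$ and $u\cdot N=0$. Its flow at time $\delta$ converges uniformly to $\Psi$ as $\delta\to0$.
\end{lemma}

\begin{proof}
Let $\nu\in C_c^\infty([0,1[)$ satisfy $\nu(0)=0$ and $\nu'(0)=1$. In the time variable $s=t/\delta$, prescribe the surface $\eta=\hat\eta(s)+\delta\nu(s)\,u_0\cdot N$, and solve
\[
(\partial_s+\Lie_{E_\eta v})w=0,\qquad v=U(\eta,\partial_s\eta,w),\qquad w(0)=\delta E_{\eta_0}u_0 .
\]
Local existence follows from the proof of Proposition~\ref{prop:exist}, with the equation for the surface omitted. As the surface is given, $\|E_\eta v\|_\sigma\le C_\sigma(1+\nm{w}_\sigma)$. Then \eqref{eq:transport} gives
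\[
\frac{\mathrm d}{\mathrm ds}\nm{w}_\sigma\le C_\sigma(1+\nm{w}_{\sigma-1})\nm{w}_\sigma .
\]
So, for small $\delta$, the solution exists for $0\le s\le1$ and $w=O(\delta)$. Consequently the flow of $v$ at $s=1$ converges to $\Psi$.

The field $u(t)=\delta^{-1}v(t/\delta)$ equals $u_0$ at $t=0$ and satisfies $\pt\eta=u\cdot N$. As in Proposition~\ref{prop:equiv}, it solves \eqref{eq:lie} with $f=0$ and some pressure $\hat p$. Set $P=-\hat p|_{\Sigma_\eta}-H(\eta)$. Then \eqref{eq:euler} holds with $p=\hat p+P$ and $f=\nabla_xP$.
\end{proof}

\subsection{Stokes Drift}

\begin{lemma}\label{lem:drift}
Let $\eta_0$ be the surface of a state. For every point of $\overline{\Omega_{\eta_0}}$, there is a path starting from $\eta_0$ whose displacement sends this point into $\omega\times\R$.
\end{lemma}

\begin{proof}
After following the segment from $\eta_0$ to $0$, we may assume that $\eta_0=0$. Fix $1\le i\le d$, and put $Y=y+b$ and $\xi=x_i-s$. The field $\varepsilon\nabla(\cosh Y\sin\xi)$ is divergence free and tangent to the bottom. Along its trajectories,
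\[
\frac{\mathrm d\xi}{\mathrm ds}=-1+\varepsilon\cosh Y\cos\xi,\qquad
\frac{\mathrm dY}{\mathrm ds}=\varepsilon\sinh Y\sin\xi ,
\]
so that $I=Y-\varepsilon\sinh Y\cos\xi$ is constant. For small $\varepsilon$ and $0\le I\le2b$, the level sets of $I$ are the graphs
\[
Y=Y_\varepsilon(\xi,I)=I+\varepsilon\sinh I\cos\xi+\varepsilon^2\sinh I\cosh I\cos^2\xi+O(\varepsilon^3).
\]
The level $I=0$ is the bottom. Choose $I_\varepsilon=b+O(\varepsilon^2)$ such that $Y_\varepsilon(\cdot,I_\varepsilon)$ has mean $b$. The surface $\eta_\varepsilon(s,x)=Y_\varepsilon(x_i-s,I_\varepsilon)-b$ has mean zero and is carried by the field. The field is therefore equal to $U(\eta_\varepsilon,\partial_s\eta_\varepsilon,0)$.

On the level $I$, the variable $\xi$ decreases by $2\pi$ in the time
\[
\tau(I)=\int_0^{2\pi}\frac{\mathrm d\xi}{1-\varepsilon\cosh Y_\varepsilon\cos\xi}
=\int_0^{2\pi}\partial_IY_\varepsilon\dd\xi=2\pi+\pi\varepsilon^2\cosh2I+O(\varepsilon^3).
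\]
During this time, $x_i$ increases by $\tau(I)-2\pi$. This is positive for small $\varepsilon$, uniformly in $0\le I\le I_\varepsilon$. So the coordinate $x_i$ of every particle, including those on the boundary, tends to $+\infty$ and takes every value modulo $2\pi$.

Now go from $0$ to $\eta_\varepsilon(0)$ along a segment. Follow $\eta_\varepsilon(s)$ until $x_i$ has a prescribed value, and return to $0$ along a segment. The two segments move the particle by $O(\varepsilon)$. The other horizontal coordinates do not change. Doing this for $i=1,\dots,d$ brings the horizontal position within $O(\varepsilon)$ of any prescribed point. It remains to choose that point in $\omega$, and $\varepsilon$ small.
\end{proof}

\subsection{Exact Control of the Kelvin Class}

\begin{lemma}\label{lem:remove}
Let $(\eta,u,\Phi)$ be a marked state. Let $\gamma$ be a smooth one-form on $\overline{\Omega_0}$ with $\Phi(\supp\gamma)\subset\omega\times\R$. For small $\delta$, there is an admissible solution on $[0,\delta]$ which starts from this marked state and changes its Kelvin class by exactly $-[\gamma]$. It moves the surface and the particles by $O(\delta)$.
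\end{lemma}

\begin{proof}
Let $\alpha_0=E_\eta(\Phi_*\gamma)$. The horizontal projection of its support is a compact subset of $\omega$. Choose $\zeta\in C_c^\infty(\omega)$ equal to $1$ near this set, and apply Lemma~\ref{lem:pulse} with $h=0$. The force \eqref{eq:force} is supported in $\supp\zeta\times\R$, and it vanishes near $t=0$ and $t=\delta$.

The support of $\alpha$ moves with bounded speed, so $\zeta\alpha=\alpha$ on $[0,\delta]$ when $\delta$ is small. Let $\Phi_t$ be the marking at time $t$. The equation for $\alpha$ gives $\Phi_t^*\alpha(t)=\gamma$. Hence $[\Phi_t^*f]=-\beta'(t)[\gamma]$, and we integrate \eqref{eq:kelvin}.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:potential}]
Let $z_0=(\eta_0,u_0)$ and $\Omega_0=\Omega_{\eta_0}$, and mark $z_0$ by the identity. Call a triple $(\eta,\Phi,\gamma)$ \emph{accessible} if there is a sequence of admissible solutions starting from $z_0$, with durations tending to zero, whose final marked states satisfy
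\[
\eta_n\to\eta\ \text{ in }C^\infty,\qquad\Phi_n\to\Phi\ \text{ uniformly},\qquad[\Phi_n^*u_n]=[\gamma]\ \text{ for all }n .
\]
No bound is required on $u_n$. The triple $(\eta_0,\mathrm{id},u_0)$ is accessible, in time zero. If $(\eta,\Phi,\gamma)$ is accessible, we claim that so are the following triples:
\begin{enumerate}
\item $(\hat\eta(1),\Psi\circ\Phi,\gamma)$, for any path $\hat\eta$ starting from $\eta$, with displacement $\Psi$;
\item $(\eta,\Phi,\gamma-\gamma')$, for any smooth one-form $\gamma'$ with $\Phi(\supp\gamma')\subset\omega\times\R$.
\end{enumerate}

For (1), let $\nu(s)$ be smooth, equal to $1$ near $0$ and to $0$ near $1$. For large $n$, $\hat\eta+\nu(s)(\eta_n-\eta)$ is a path starting from $\eta_n$, and its displacement $\Psi_n$ tends to $\Psi$. Apply Lemma~\ref{lem:prescribed} to $(\eta_n,u_n)$ and this path. Take $\delta<1/n$ so small that the flow is within $1/n$ of $\Psi_n$. By Proposition~\ref{prop:pressure}, some admissible solution of duration less than $2/n$ ends within $1/n$ of the resulting marked state, for a fixed metric on marked states. It uses a pressure force, so the Kelvin class is unchanged.

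For (2), note that $\Phi_n(\supp\gamma')\subset\omega\times\R$ for large $n$. Apply Lemma~\ref{lem:remove} with $\delta$ small enough in terms of $n$. This proves the claim.

By Lemma~\ref{lem:drift} and compactness, $\overline{\Omega_0}$ is covered by relatively open sets $O_1,\dots,O_J$ with the following property. For each $j$, some path starting from $\eta_0$ has a displacement that maps $\overline{O_j}$ into $\omega\times\R$. Let $(\chi_j)$ be a smooth partition of unity subordinate to this cover. For $j=1,\dots,J$ in turn, apply (1) with the $j$-th path, then (2) with $\gamma'=\chi_ju_0$, then (1) with the reversed path. We find that
\[
\big(\eta_0,\ \mathrm{id},\ (1-\chi_1-\dots-\chi_j)u_0\big)
\]
is accessible for each $j$. For $j=J$, this means that $z_0$ can be driven to some potential state $z'$ in arbitrarily short time.

Write $z_*=(\eta_*,\nabla\psi_*^{\eta_*})$. Apply Lemma~\ref{lem:prescribed} to $z'$ and to the segment joining its surface to $\eta_*$. The final state is potential with $u\cdot N=0$, so it is $(\eta_*,0)$. By Proposition~\ref{prop:pressure} and Lemma~\ref{lem:kick}, and with a suitable marking of $z_*$, we get $z'\rightsquigarrow z_*$ in an arbitrarily short time $\delta$. Only pressure forces are used in this last stage, so the final states are potential.
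\end{proof}

\section{Theorem~\ref{thm:potential} Implies Theorems~\ref{thm:main} and~\ref{thm:approx}}\label{sec:end}

\begin{proof}[Proof of Theorem~\ref{thm:main}]
Fix $s$ large in terms of $k$ and $d$. Let $\varepsilon_0$ be given by Theorem~\ref{thm:zhu} for the time $T/4$. Apply Theorem~\ref{thm:potential} with $z_*=(0,0)$. It drives $(\eta_0,u_0)$, in time less than $T/4$, to a potential state $(\eta,\nabla\psi^\eta)$ with $\int\psi\dd x=0$ and $\|(\eta,\psi)\|_{H^{s+1/2}\times H^s}<\varepsilon_0$.

Theorem~\ref{thm:zhu} then drives this state to rest in time $T/4$, with a force $\nabla_xP$ supported in $\omega\times\R$. For $s$ large, \eqref{eq:zak} and Sobolev's embedding show that this force and this solution have the required regularity. We leave the fluid at rest until $t=T/2$.

In the same way, $(\eta_1,-u_1)$ can be driven to rest in time $T/2$. The reversal of that solution leads from rest to $(\eta_1,u_1)$, and we use it on $[T/2,T]$. Uniqueness follows from Lemma~\ref{lem:compare}.
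\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:approx}]
Let $z_0$ be the initial state, and let $(\eta_1,u_1)$ be the target. By Theorem~\ref{thm:potential}, $(\eta_1,-u_1)$ can be driven to a potential state in arbitrarily short time. By reversal, some admissible force $f$ drives a potential state $z_*$ exactly to $(\eta_1,u_1)$ in that time. By Theorem~\ref{thm:potential} again, $z_0$ can be driven to states $z_n\to z_*$, in times that tend to zero. We then apply the force $f$ to $z_n$, and conclude by Proposition~\ref{prop:stable}.
\end{proof}

\appendix

\section{Paradifferential Calculus}\label{app:para}

We use the paradifferential operators on $\Td$ of \cite[Appendix B]{Zhu}; see also \cite{Metivier}. They annihilate constants, and their ranges consist of functions of mean zero. The operator $T_a$ preserves real functions if $a(x,-\xi)=\overline{a(x,\xi)}$.

An operator has order $m$ if it maps $H^{s+m}$ to $H^s$ for all $s$. Let $a$ and $a'$ be symbols of orders $m$ and $m'$, with regularity $W^{\varrho,\infty}$ in $x$. Then $T_a$ has order $m$. The usual expansions of $T_aT_{a'}$ and $T_a^*$ hold, with remainders of orders $m+m'-\varrho$ and $m-\varrho$. All operator norms are controlled by seminorms of the symbols. For functions on $\Td$ and $s>0$,
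\begin{equation}\label{eq:paraproduct}
\|av-T_av\|_s\le C\|a\|_s\|v\|_{L^\infty}.
\end{equation}

The next result is proved in \cite[Sections 3 and 4]{ABZ}, following \cite{AM}. The estimates are stated on the torus in \cite[Sections 3.1 and 3.2]{Zhu}.

\begin{theorem}[Alazard--Burq--Zuily]\label{thm:ABZ}
There are symbols $\lambda=\lambda^{(1)}+\lambda^{(0)}$ and $\ell=\ell^{(2)}+\ell^{(1)}$ with the following properties. Their components are smooth functions of $(\nabla_x\eta,\nabla_x^2\eta,\xi)$ for $\xi\ne0$, homogeneous in $\xi$ of the indicated degrees, and the corresponding operators preserve real functions. We have
\begin{gather*}
\lambda^{(1)}=\sqrt{(1+|\nabla_x\eta|^2)|\xi|^2-(\nabla_x\eta\cdot\xi)^2},\qquad
\ell^{(2)}=(1+|\nabla_x\eta|^2)^{-3/2}(\lambda^{(1)})^2,\\
\operatorname{Im}\lambda^{(0)}=-\tfrac12\partial_\xi\cdot\partial_x\lambda^{(1)},\qquad
\operatorname{Im}\ell^{(1)}=-\tfrac12\partial_\xi\cdot\partial_x\ell^{(2)} .
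\end{gather*}
Let $s>3+d/2$, and write $\nabla\psi^\eta|_{\Sigma_\eta}=(V_\psi,W_\psi)$. Then
\[
\|G(\eta)\psi-T_\lambda(\psi-T_{W_\psi}\eta)+T_{V_\psi}\cdot\nabla_x\eta\|_{s+1/2}\le C\|\psi\|_s,\qquad
\|H(\eta)+T_\ell\eta\|_{2s-2-d/2}\le C,
\]
where $C$ depends on $\|\eta\|_{s+1/2}$ and on a positive lower bound for $b+\eta$.
\end{theorem}

Set $\G=\frac12(T_\lambda+T_\lambda^*)$ and $\LL=\frac12(T_\ell+T_\ell^*)$. By the two identities for the imaginary parts, $\G-T_\lambda$ has order $-1$ and $\LL-T_\ell$ has order $0$. Thus $\G\LL-T_\lambda T_\ell$ has order $1$.

Suppose that $\sigma\ge\sigma_0$, $\|\eta\|_\sigma\le M$ and $b+\eta\ge1/M$. Apply the theorem with $s=\sigma-1$ and $\psi=H(\eta)$. We have $\|\psi\|_{\sigma-1}\le C(1+\|\eta\|_{\sigma+1})$, and $V_\psi$, $W_\psi$ are bounded in $L^\infty$. Moreover $2s-2-d/2\ge\sigma+1/2$. Hence
\begin{equation}\label{eq:GH}
\|G(\eta)H(\eta)+\G\LL\eta\|_{\sigma-1/2}\le C(\sigma,M)(1+\|\eta\|_{\sigma+1}).
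\end{equation}

\section{A Linear Equation}\label{app:linear}

\begin{proposition}\label{prop:linear}
Let $\eta$ and $V$ be Lipschitz in $t\in[0,T]$ with values in $C^\infty(\Td)$. Suppose that $\mu\ge1$ and
\[
\|\eta\|_{\sigma_0}\le M,\qquad\|\pt\eta\|_{W^{2,\infty}}+\|V\|_{W^{1,\infty}}\le M\mu .
\]
Define $\PP$ by \eqref{eq:P}, and let $S\in L^\infty([0,T],C^\infty)$ have mean zero. Then $\PP X=S$ has a unique solution, smooth in $x$, with $X(0)=\pt X(0)=0$. It has mean zero. For $\sigma\ge\sigma_0$, with $C=C(\sigma,M)$,
\[
\|X(t)\|_{\sigma+1}+\mu^{-1}\|\pt X(t)\|_{\sigma-1/2}
\le C\exp\Big(C\int_0^t(\mu^2+\|\pt V\|_{L^\infty})\Big)\int_0^t\|S\|_{\sigma-1/2}.
\]
\end{proposition}

\begin{proof}
Let $D=\pt+T_V\cdot\nabla_x$ and $\Lambda(t)=\mu^2+\|\pt V\|_{L^\infty}$. The equation is equivalent to
\begin{equation}\label{eq:system}
DX=Y,\qquad DY+\G\LL X=S+RX,
\end{equation}
where $R=T_{\pt V}\cdot\nabla_x+(T_V\cdot\nabla_x)^2-T_{V\otimes V}:\nabla_x^2$ has order $1$ and norm at most $C\Lambda$.

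As in \cite{ABZ}, we commute with a power of the principal symbol. Let $\Gamma$ be the paradifferential operator with symbol $(\lambda^{(1)}\ell^{(2)})^{(\sigma-3)/3}$. It is elliptic of order $\sigma-3$. Its symbol has zero Poisson bracket with $\lambda^{(1)}\ell^{(2)}$, so $[\G\LL,\Gamma]$ has order $\sigma-2$. The commutator of $D$ with $\G$, $\LL$ or $\Gamma$ has the same order as that operator, and norm at most $C\mu$.

Set $X_1=\G\LL\Gamma X$, $Y_1=\LL\Gamma Y$, and $Z=\|X\|_{\sigma+1}+\|Y\|_{\sigma-1/2}$. Then
\[
DX_1=\G Y_1+r_1,\qquad DY_1=-\LL X_1+r_2,\qquad
\|r_1\|_1+\|r_2\|_{1/2}\le C(\Lambda Z+\|S\|_{\sigma-1/2}).
\]
By ellipticity and G\aa rding's inequality, for $K=K(\sigma,M)$ large, the energy
\[
\mathcal E=(\LL X_1,X_1)+(\G Y_1,Y_1)+K(\|X\|_0^2+\|Y\|_0^2)
\]
is equivalent to $Z^2$. When we differentiate it, the terms $2(\LL X_1,\G Y_1)$ and $-2(\G Y_1,\LL X_1)$ cancel. The operator $T_V\cdot\nabla_x$ is skew-symmetric up to an operator of order $0$ and norm $C\mu$. So the transport terms, like the terms with $\pt\G$ and $\pt\LL$, contribute at most $C\mu Z^2$. Hence
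\[
\frac{\mathrm d\mathcal E}{\mathrm dt}\le C\Lambda\,\mathcal E+C\|S\|_{\sigma-1/2}\,\mathcal E^{1/2}.
\]
Since $\|\pt X\|_{\sigma-1/2}\le C\mu Z$, Gronwall's lemma gives the estimate, and with it the uniqueness.

For existence, replace $D$ by $D-\varepsilon\Delta_x$ in \eqref{eq:system}. On the scale $H^{s+3/2}\times H^s$ the other terms have order at most $3/2$, so this parabolic system has a solution. By G\aa rding's inequality, the new terms in $\mathrm d\mathcal E/\mathrm dt$ are at most
\[
-C^{-1}\varepsilon\big(\|X\|_{\sigma+2}^2+\|Y\|_{\sigma+1/2}^2\big)+C\varepsilon Z^2 .
\]
The estimates are therefore uniform in $0<\varepsilon\le1$, for every $\sigma$, and we let $\varepsilon\to0$. Finally, the mean of $\PP X$ is the second time derivative of the mean of $X$, so $X$ has mean zero.
\end{proof}

\end{document}
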